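\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
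\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Subcritical transition at the $\nu^{1/3}$ threshold for Landau damping in a weakly collisional two-species plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a current-carrying plasma with weak Fokker--Planck collisions of frequency $\nu$ on $\T_x\times\R_v$. The equilibrium is a pair of drifting Maxwellians, fixed independently of $\nu$, which is linearly stable and lies near the boundary of linear stability. We show that (A) Sobolev perturbations of size $c\nu^{1/3}$ Landau damp, and (B) for every $\delta>0$ and in every Sobolev space, some perturbations of size $\nu^{1/3-\delta}$ produce an electric field whose size is independent of $\nu$. Earlier results above the threshold give inflation of high norms while the field stays small. Here the plasma leaves a fixed neighborhood of the equilibrium, so $1/3$ is the exponent of a true subcritical transition. In the proof, a chain of plasma echoes assembles a thin critical layer, which then grows self-similarly on the free energy of the current.
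\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
The subject of this paper is the two-species Vlasov--Poisson--Fokker--Planck system for $x\in\T=\R/2\pi\Z$ and $v\in\R$:
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\partial_tF_j+v\partial_xF_j+\kappa_jE\partial_vF_j=\nu\cL_jF_j,\qquad j=1,2,\\
&\cL_jF=\partial_v\big(\theta_j\partial_vF+(v-u_j)F\big),\\
&\lambda^2\partial_xE=\textstyle\sum_jq_j\int F_j\dd v,\qquad \int E\dd x=0 .
\end{aligned}\right.
\end{equation}
The charges are $q_1=1$ and $q_2=-1$, the masses are $m_j>0$, and $\kappa_j=q_j/m_j$. The parameter $\lambda$ measures the Debye length against the size of the box. Each species relaxes, through the Lenard--Bernstein operator \cite{LB}, to its own Maxwellian
\[
\mu_j(v)=(2\pi\theta_j)^{-1/2}e^{-(v-u_j)^2/2\theta_j}.
\]
Thus $(\mu_1,\mu_2)$ is an equilibrium for every $\nu$, and it carries a current when $u_1\ne u_2$. We ask how large a perturbation must be, as $\nu\to0$, to drive the plasma away from it.

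Without collisions, small Gevrey perturbations of a linearly stable equilibrium Landau damp \cite{MV,BMM}. In Sobolev spaces, chains of plasma echoes obstruct the linear theory \cite{B21,Zil}. Bedrossian \cite{B17} showed that collisions suppress these chains for Sobolev perturbations of a Maxwellian of size $c\nu^{1/3}$. He presented this as the kinetic counterpart of the transition threshold problem for shear flows \cite{TTRD}, and conjectured that the exponent is sharp. Chaturvedi, Luk and Nguyen \cite{CLN} proved the same threshold for the Landau operator. Gevrey data are treated in \cite{Luo24,BZZ1,BZZ2} and rough data in \cite{ZZ1}. Very recently, Zhao and Zi \cite{ZZ2} for the Landau operator, and Luo \cite{Luo26} for the Fokker--Planck operator, showed that data exceeding $\nu^{1/3}$ by a power of $\log(1/\nu)$ can inflate high Sobolev norms.

These last results locate the point at which the damping \emph{estimates} fail. They do not produce a \emph{transition}, and near a single Maxwellian none can occur: the relative entropy bounds $\norm{E(t)}_{L^2}$ and $\norm{F(t)-\mu}_{L^1}$ by the size of the data for all time. A transition needs free energy. Since the work of Dupree \cite{Dup}, physicists have expected that a current too weak for linear instability can feed a nonlinear one, and simulations support this \cite{BTD,LDK}. We prove that such a transition occurs, and that its threshold exponent in Sobolev spaces is exactly $1/3$.

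Linear stability is read from the dispersion function
\[
Z(z)=-\int_\R\frac{G'(v)}{v-z}\dd v=\int_0^\infty te^{izt}\widehat G(t)\dd t\quad(\im z>0),\qquad G=\frac{\mu_1}{m_1}+\frac{\mu_2}{m_2},
\]
which extends to an entire function. The Penrose condition \cite{Pen} is that $\lambda^2k^2+Z(z)\neq0$ for all integers $k\ge1$ and all $\im z\ge0$. We assume that
\begin{equation}\label{H}
m_1\ne m_2,\qquad\text{and}\qquad Z(z)\in(-\infty,0)\ \text{ for some $z$ with }\im z>0 .
\end{equation}
The second condition says that a box of some length is unstable. For any masses and temperatures it holds once $|u_1-u_2|$ is large enough \cite{Bun,Pen}. Define $\lambda_*>0$ by
\[
\lambda_*^2=\max\{-Z(z):\ \im z\ge0,\ Z(z)\in\R\}.
\]
The Penrose condition then holds for every $\lambda>\lambda_*$. Our result is as follows.

\begin{theorem}\label{thm}
Assume \eqref{H}. There is $\lambda^*>\lambda_*$ such that for each fixed $\lambda\in(\lambda_*,\lambda^*)$ there is $e_0>0$ with the following property. For every integer $N\ge7$ and every $\delta>0$ there are $c_0,\nu_0>0$ such that, for all $\nu\in(0,\nu_0)$:
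\begin{itemize}
\item[(A)] If $F_{j,in}\ge0$ has the same mass as $\mu_j$ and $\eps=\sum_j\norm{F_{j,in}-\mu_j}_{H^N_1}\le c_0\nu^{1/3}$, then for all $t\ge0$, with constants independent of $\nu$,
\[
\norm{E(t)}_{H^N}\lesssim\frac{\eps\,e^{-\nu^{1/3}t/2}}{\jap t^{N}},\qquad
\norm{(F_j)_{\neq}(t)}_{L^2}\lesssim\eps\, e^{-\nu^{1/3}t/4},\qquad
\norm{F_j(t)-\mu_j}_{L^1}\lesssim\eps .
\]
\item[(B)] There are smooth positive data, with the same masses as the $\mu_j$, such that
\[
\sum_j\Big\|\frac{F_{j,in}}{\mu_j}-1\Big\|_{C^N(\T\times\R)}\le\nu^{1/3-\delta}
\qquad\text{and}\qquad
\sup_{0\le t\le\nu^{-1/3}}|\widehat E(t,1)|\ge e_0 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The constant $e_0$ is independent of $\nu$, $N$ and $\delta$. The growth in (B) is seen in the first Fourier coefficient of the charge density. Hence the solution leaves a fixed neighborhood of the equilibrium in $L^1$, and even in the weak topology.
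\end{remark}

\begin{remark}
Part (A) holds for all $\lambda>\lambda_*$ and is proved by known methods. The new result is (B). A more precise statement is given in Proposition \ref{prop:expl}: in a moving frame, $\widehat E(t,1)$ follows the law $(t_*-t)^{-2+i\sigma}$ until $t_*-t$ is of order one.
\end{remark}

The transition takes place in two stages, on a time scale $T$ slightly shorter than $\nu^{-1/3}$. In the first stage a smooth wave of amplitude slightly larger than $1/T$ amplifies a tiny seed through finitely many echoes, and collisions then erase the wave. What remains is a layer of height and width $1/T$ around a resonant velocity, with a shape that we can prescribe. In the second stage this layer widens by itself. The two Maxwellians have slopes of opposite sign at the resonance, and their contributions to the linear damping almost cancel. Their cubic responses do not cancel, because the masses differ. The balance between the small linear term and the cubic term is scale invariant, and it carries the layer from width $1/T$ to a width independent of $\nu$.

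Several of the ingredients have a history. The cubic amplitude equation and its explosive solutions were found formally in fluid mechanics \cite{Hic,GL} and in plasma physics \cite{BBP,BBP2}. The effect of unequal masses on the cubic term was noted in \cite{CJ}. Echo chains over a phase-mixed background wave are used in \cite{B21,Zil,DM,ZZ2,Luo26}. The weight in \S\ref{sec:echo} is related to the imbalanced weight of \cite{B21} and to the escape functions of \cite{FS}. Finite-dimensional topological shooting is standard in blow-up theory, see e.g.\ \cite{MZ}. The new steps are to run an echo chain up to the nonlinear scale with a prescribed output, to construct an exact self-similar layer, and to follow it over all scales between $T$ and $1$.

\begin{remark}[Scope]
The constant $e_0$ is small and depends on $\lambda$, and we do not describe the solution after it reaches this size. We also do not treat equilibria far from marginal stability, or nonlinear collision operators.
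\end{remark}

\subsection{Notation and conventions}
We write $\jap a=(1+|a|^2)^{1/2}$, $\norm g_{H^N_1}=\sum_{a+b\le N}\norm{\jap v\partial_x^a\partial_v^bg}_{L^2}$ and $\norm\cdot_2=\norm\cdot_{L^2_{x,v}}$. The function $g_{\neq}$ is $g$ minus its $x$-average. Fourier transforms are normalized by
\[
\widehat\mu(\xi)=\int e^{-i\xi v}\mu\dd v,\qquad E_k=\widehat E(k)=\frac1{2\pi}\int e^{-ikx}E\dd x,\qquad \widehat g(k,\xi)=\frac1{2\pi}\iint e^{-ikx-i\xi v}g\dd x\dd v .
\]
A \emph{field} is a real function of $(t,x)$ with zero mean in $x$. The species index is dropped when a statement holds for each species. The symbol $o(1)$ refers to $\nu\to0$. We use the standard Cauchy theory (cf.\ \cite{Deg}): \eqref{VP} is locally well posed in $H^N_1$, and nonnegative Schwartz data give global smooth solutions that depend continuously on the data.

\section{Outline of the proof}
\subsection{Reformulation of the problem}
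We work in a frame moving with a velocity $V$, chosen in Lemma \ref{lem:profile}. Outside the appendix, $u_j$ and $\mu_j$ refer to this frame, while $Z$ always refers to the original one. The perturbation $g=F-\mu$ solves
\[
P_Eg=-\kappa E\mu',\qquad P_E=\partial_t+v\partial_x+\kappa E\partial_v-\nu\cL .
\]
As in \cite{B17}, we integrate $P_0$ in Fourier variables. It transports along $\dot\xi=\nu\xi-k$ and multiplies by $S=\exp(-\nu\int(\theta\xi^2+iu\xi))$. Over a time interval of length $h$,
\begin{equation}\label{S}
|S|\le e^{-ck^2\min(\nu h^3,\,h/\nu)},\qquad\text{and}\qquad |S|\le e^{-c\xi^2}\ \text{ if }h\ge1/(2\nu),
\end{equation}
where $\xi$ is the final frequency. The first bound holds because either $|\xi|\ge|k|/2\nu$ or $|\dot\xi|\ge|k|/2$. The second holds because $\xi$, as a function of $\nu t$, lies in a fixed two-dimensional space. Below, $S$ denotes any product of such factors.

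Put $t_\nu=(1-e^{-\nu t})/\nu$. The characteristic that reaches $\xi=0$ at time $t$ has $\xi=k(t-t')_\nu$ at time $t'$. Therefore
\begin{equation}\label{volt}
E_k+K_k*E_k=\sum_j\frac{q_j}{ik\lambda^2}\Big(S\,\widehat g_j(0,k,kt_\nu)-i\kappa_j\int_0^tS\,\xi\,\widehat{Eg_j}(t',k,\xi)\Big|_{\xi=k(t-t')_\nu}\dd t'\Big),
\end{equation}
where $*$ is causal convolution in time and
\[
K_k(t)=\lambda^{-2}\sum_jm_j^{-1}\,t_\nu\exp\Big(-iu_jkt-\theta_jk^2\int_0^ts_\nu\dd s\Big).
\]
Let $K^0_k$ be this kernel for $\nu=0$, and set
\[
D_k=1+\int_0^\infty K_k^0\dd t,\qquad \gamma=1-\lambda_*^2/\lambda^2 .
\]
For $k\ge1$ we have $D_k=1+Z(V)/(\lambda k)^2$. The next lemma is proved in the appendix.

\begin{lemma}[Linear theory]\label{lem:lin}
Let $\lambda>\lambda_*$, and let $\nu$ be small depending on $\lambda$.
\begin{itemize}
\item[(a)] $\int e^{|k|t}|K_k|\dd t\lesssim k^{-2}$ and $\int e^{|k|t}|K_k-K_k^0|\dd t\lesssim\nu k^{-2}$.
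\item[(b)] $(1+K_k*)^{-1}=1+R_k*$, where $\int e^{a|k|t}|R_k|\dd t\le C$ and $a,C>0$ depend on $\lambda$.
\item[(c)] Uniformly for $\lambda$ near $\lambda_*$, the norm of $(1+K_k*)^{-1}$ on $L^2_t$ is $O(1/\gamma)$ for $|k|=1$ and $O(1)$ for $|k|\ge2$.
\end{itemize}
\end{lemma}

\subsection{The two stages}
For a complex-valued $\varphi\in C_c^\infty(0,1)$, let $h_\varphi$ be the real perturbation that vanishes for the second species and, for the first, has only the modes $k=\pm1$, with
\[
\widehat h_\varphi(1,\xi)=T^{-2}\varphi(\xi/T).
\]
This is a layer of height and width $1/T$, and its $L^2$ norm is of order $T^{-3/2}$.

\begin{proposition}[Echo stage]\label{prop:echo}
Fix $\lambda>\lambda_*$, $V$, $N$, $\delta$, and a bounded subset $\cU$ of a finite-dimensional subspace of $C_c^\infty(0,1)$. For small $\nu$ there are times $t_{\rm e}\le T$, with $T\to\infty$ and $\nu T^3\to0$, and Schwartz data $g_{in}$ with zero $x$-average, depending affinely on $\varphi\in\cU$, such that $\sum_j\norm{g_{j,in}/\mu_j}_{C^N}\le\nu^{1/3-\delta}$ and
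\begin{equation}\label{landing}
\sup_{\varphi\in\cU}\ T^{3/2}\norm{g(t_{\rm e})-h_\varphi}_2=o(1).
\end{equation}
\end{proposition}

\begin{proposition}[Explosive stage]\label{prop:expl}
Let $\lambda-\lambda_*>0$ be sufficiently small. There are $V,\sigma\in\R$, $\alpha>0$, $r_0\ge1$ and a set $\cU$ as above, all independent of $\nu$, with the following property. Let $T\to\infty$ and $\nu T^3\to0$. Consider smooth solutions that depend continuously on $\varphi\in\cU$ and satisfy \eqref{landing}. For small $\nu$, one of them satisfies
\[
\int_r^{2r}\big|E_1(t_{\rm e}+T-z)-\alpha z^{-2}(z/T)^{i\sigma}\big|^2\dd z\le\frac14\int_r^{2r}\alpha^2z^{-4}\dd z
\qquad\text{for all }r_0\le r\le T/20 .
\]
\end{proposition}

Theorem \ref{thm}(B) follows on taking $r=r_0$, with $e_0=\alpha/(8r_0^2)$. Proposition \ref{prop:expl} is proved in \S\ref{sec:resp}--\ref{sec:expl}, Proposition \ref{prop:echo} in \S\ref{sec:echo}, and Theorem \ref{thm}(A) in \S\ref{sec:stab}.

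\section{Response estimates in the critical layer}\label{sec:resp}
In this section the field $E$ is given, and we estimate the field that it induces. Here and in \S\ref{sec:expl}, constants are uniform for $\lambda$ near $\lambda_*$ and $V$ near the velocity $V_*$ of Lemma \ref{lem:Z}. In particular $|\mu_j'(0)|\approx1$.

\subsection{Setting and norms}
Time is negative. We write $t=-r$ and $I_r=[-2r,-r]$, and treat two settings together.
\begin{itemize}
\item[(C)] The collisional problem: $p=\mu'$, $0<\nu\le T^{-3}$ and $-T\le t\le-1$. All functions are extended by zero to $t<-T$.
\item[(M)] The scale invariant model: $p\equiv\mu'(0)$, $\nu=0$ and $-\infty<t<0$.
\end{itemize}
Given $E$ and data $h$ (with $h=0$ in (M)), the solution of $P_Eg=-\kappa Ep$ is $g=U[E]+W$, where
\[
P_0U[E]=-\kappa Ep,\qquad P_EW=-\kappa E\partial_vU[E],
\]
and $U=0$, $W=h$ at the initial time. The nonlinear part of the induced field is
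\[
\cN_k[E,h]=\frac1{ik\lambda^2}\sum_jq_j\widehat W_j(t,k,0).
\]
In (M) we call it $\cN^0[E]$. By \eqref{volt}, a solution of \eqref{VP} with $g(-T)=h$ satisfies
\begin{equation}\label{closed}
(1+K_k*)E_k=\cN_k[E,h].
\end{equation}

Let $w>0$ satisfy $w(r')\le(r'/r)^{1/4}w(r)$ for $r'\ge r$, and also $w(T)\ge1$ in (C). Define
\[
\nn E_w=\sup_r\frac{r^{3/2}}{w(r)}\norm E_{L^2(I_r;H^1)},\qquad
\nn g_w=\sup_r\frac{r^{3/2}}{w(r)}\norm{g(-r)}_2,\qquad \norm h_*=T^{3/2}\norm h_2 .
\]
The first norm is also used for scalar functions of time, and we omit $w$ when $w\equiv1$. All estimates are causal, so they remain true when every supremum is restricted to $r\ge r'$. Dyadic summation gives
\begin{equation}\label{dyadic}
\norm E_{L^2(-\infty,-r;H^1)}\lesssim r^{-3/2}w(r)\nn E_w,\qquad \int_{I_r}|t|\,\norm{E}_{H^1}\dd t\lesssim w(r)\nn E_w .
\end{equation}
Since $\nu T\le1$, the identity
\begin{equation}\label{energy}
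\tfrac12\tfrac{\mathrm d}{\mathrm dt}\norm g_2^2+\nu\theta\norm{\partial_vg}_2^2=\tfrac\nu2\norm g_2^2+\langle P_Eg,g\rangle
\end{equation}
bounds $\norm{g(t)}_2$ by a constant times the initial norm plus $\int^t\norm{P_Eg}_2$.

\subsection{Transport and averaging}
\begin{lemma}\label{lem:U}
(a) $\nn{U[E]}_w+\nn{r^{-1}\partial_vU[E]}_w\lesssim\nn E_w$.

(b) If $P_0W=\partial_v\Phi_1+\Phi_0$ and $\tilde I=[-3r,-r]$, then
\[
\Big(\sum_{k\ne0}\int_{I_r}|\widehat W(t,k,0)|^2\dd t\Big)^{1/2}\lesssim\sup_{\tilde I}\norm W_2+r^{3/2}\norm{\Phi_1}_{L^2(\tilde I;L^2)}+r^{1/2}\norm{\Phi_0}_{L^2(\tilde I;L^2)} .
\]
\end{lemma}
\begin{proof}
(a) We have $\widehat U(t,k,\xi)=-\kappa\int^tS\,E_k(s)\,\widehat p(\xi(s))\dd s$ with $\xi(s)=e^{-\nu(t-s)}\xi+k(t-s)_\nu$. In (M) this reads
\begin{equation}\label{Umodel}
\widehat U(t,k,\xi)=-2\pi\kappa\mu'(0)|k|^{-1}E_k(t+\xi/k)\mathbf 1_{\xi/k<0}.
\end{equation}
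In (C), the kernel $\jap{\xi(s)}|\widehat p(\xi(s))|$ has integral $O(1)$ in $\xi$ and $O(1/|k|)$ in $s$, and $|\xi|\lesssim|ks|\jap{\xi(s)}$. By \eqref{Umodel} or Schur's test,
\[
\norm{U(t)}_2\lesssim\norm E_{L^2(-\infty,t;H^{-1/2})},\qquad\norm{\partial_vU(t)}_2\lesssim\norm{sE(s)}_{L^2(-\infty,t;H^{1/2})}.
\]
Summing over dyadic intervals gives (a).

(b) For $0<\tau<r/|k|$, integration along a characteristic gives
\[
|\widehat W(t,k,0)|\le|\widehat W(t-\tau,k,k\tau_\nu)|+\int_0^\tau\big(r|\widehat\Phi_1|+|\widehat\Phi_0|\big)(t-s,k,ks_\nu)\dd s .
\]
Average in $\tau$, apply Cauchy--Schwarz, and integrate over $I_r$. The map $(t,\tau)\mapsto(t-\tau,k\tau_\nu)$ has Jacobian $\approx|k|$, and the claim follows. If $t-\tau<-T$ in (C), the first term is replaced by $|\widehat W(-T,k,k(t+T)_\nu)|$, whose norm is $O(\norm{W(-T)}_2)$.
\end{proof}

Let $\alpha>0$ be small. We call a field \emph{regular} if $\norm{E(t)}_{H^2}\lesssim\alpha r^{-2}$.

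\begin{lemma}\label{lem:lip}
Let $E'$ be regular, and let $g',W'$ be its response with zero data. Then
\begin{equation}\label{reg}
\nn{g'}+\nn{\partial_xg'}+\nn{r^{-1}\partial_vg'}\lesssim\alpha,\qquad \nn{W'}+\nn{\partial_x\cN[E',0]}\lesssim\alpha^2 .
\end{equation}
If $\nn E\lesssim\alpha$, and $g,W$ are the response to $E$ with data $h$, then
\begin{equation}\label{lip}
\nn{W-W'}_w+\nn{\cN[E,h]-\cN[E',0]}_w\lesssim\alpha\nn{E-E'}_w+\norm h_* .
\end{equation}
\end{lemma}
\begin{proof}
The bounds on $W'$ and $g'$ follow from \eqref{dyadic}, \eqref{energy} and Lemma \ref{lem:U}(a). Next,
\[
P_{E'}\partial_xW'=-\kappa E'\partial_vU[\partial_xE']-\kappa\,\partial_xE'\partial_vg',\qquad
P_{E'}\partial_vg'=-\partial_xg'+\nu\partial_vg'-\kappa E'p' .
\]
Hence $\nn{\partial_xW'}\lesssim\alpha^2+\alpha\nn{r^{-1}\partial_vg'}$ and $\nn{r^{-1}\partial_vg'}\lesssim\alpha+\nn{\partial_xW'}$, which closes for small $\alpha$. (In (M), first cut $E'$ off at large $r$ to make these norms finite, then pass to the limit.) Lemma \ref{lem:U}(b), applied to $P_0\partial_xW'=-\kappa\partial_v\partial_x(E'g')$, completes \eqref{reg}. For \eqref{lip}, write $\tilde E=E-E'$. Apply \eqref{energy} to the first and Lemma \ref{lem:U}(b) to the second of the identities
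\[
P_E(W-W')=-\kappa E\partial_vU[\tilde E]-\kappa\tilde E\partial_vg',\qquad
P_0(W-W')=-\kappa\partial_v\big(E(g-g')+\tilde Eg'\big).\qedhere
\]
\end{proof}

\subsection{Expansion of the first two modes}
Fix $k\in\{1,2\}$. Put $\xi_1=k(t-t_1)_\nu$ and $\xi_2=e^{-\nu(t_1-t_2)}\xi_1+(k-l)(t_1-t_2)_\nu$, and define
\begin{align*}
\cB_1(E;g)(t)&=-i\kappa\int_{t_1<t}S\,\xi_1\,\widehat{Eg}(t_1,k,\xi_1)\dd t_1,\\
\cB_2(E,E';g)(t)&=-\kappa^2\sum_l\iint_{t_2<t_1<t}S\,\xi_1\xi_2\,E_l(t_1)\,\widehat{E'g}(t_2,k-l,\xi_2)\dd t_2\dd t_1 .
\end{align*}
We have $|\xi_1|\lesssim|t_1|$, $|\xi_2|\lesssim\jap l|t_2|$ and $\partial_t\xi_1\approx\partial_t\xi_2\approx1$. Minkowski's inequality and Cauchy--Schwarz in $l$ give
\[
\norm{\cB_2}_{L^2(I_r)}\lesssim\iint_{t_2<t_1<-r}|t_1|\norm{E(t_1)}_{H^1}\,|t_2|\norm{E'(t_2)}_{H^1}\,\norm{g(t_2)}_2\dd t_2\dd t_1,
\]
and likewise for $\cB_1$. By \eqref{dyadic}, both forms are bounded for $\nn\cdot$, and also for $\nn\cdot_w$ when any one argument carries the weight. Let $h^{\rm f}$ solve $P_0h^{\rm f}=0$ with data $h$. Duhamel's formula, applied twice to $P_0W=-\kappa E\partial_vg$, gives
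\[
\widehat W(t,k,0)=\widehat{h^{\rm f}}(t,k,0)+\cB_1(E;U[E])+\cB_2(E,E;U[E])+\big\{\cB_1(E;h^{\rm f})+\cB_2(E,E;W)\big\}.
\]
Summing over species, we write this term by term as
\[
\cN_k=H_k+Q_k(E,E)+C_k(E,E,E)+O_k .
\]
The forms $Q_k$ and $C_k$ are bounded in the same sense as $\cB_1$ and $\cB_2$.

Split $E=E^\flat+E^\sharp$, where $E^\flat=Ae^{ix}+\bar Ae^{-ix}$ and $A=E_1$. Define
\[
\cR_2=\cN_2-Q_2(E^\flat,E^\flat),\qquad \cR_1=\cN_1-H_1-C_1(E^\flat,E^\flat,E^\flat).
\]
We say that $E$ has \emph{type $n$} in a norm if the first $n$ of the following bounds hold in that norm:
\[
E=O(\alpha),\qquad E^\sharp=O(\alpha^2),\qquad E_2=O(\alpha^3).
\]

\begin{lemma}\label{lem:exp}
Let $E'$ be regular and $\norm h_*\lesssim\alpha^3$. Suppose that $E$ and $E'$ have type $n$ in $\nn\cdot$, and that $E-E'$ has type $n$ in $\nn\cdot_w$. Let $\Delta$ denote the difference of the values at $(E,h)$ and at $(E',0)$. Then
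\[
\nn{\Delta\cN}_w\lesssim\alpha^2\ \text{ if }n=1,\qquad
\nn{\Delta\cR_2}_w\lesssim\alpha^3\ \text{ if }n=2,\qquad
\nn{\Delta\cR_1}_w\lesssim\alpha^4\ \text{ if }n=3 .
\]
\end{lemma}
\begin{proof}
The first bound is \eqref{lip}, which also gives $\nn{\Delta O_k}_w\lesssim\alpha^4$. The other terms of $\cR_2$ are $H_2=O(\norm h_*)$, quadratic terms with a factor $E^\sharp$, and cubic terms. By parity $Q_1(E^\flat,E^\flat)=0$. So the other terms of $\cR_1$ are quadratic terms that pair $E^\flat$ with $E_2$ or $E^\sharp$ with $E^\sharp$, and cubic terms with a factor $E^\sharp$. Multilinearity gives the result.
\end{proof}

In (M) the leading terms are explicit. By \eqref{Umodel}, $\widehat U(t,1,\xi)=0$ for $\xi>0$. Hence $Q_2(E^\flat,E^\flat)=0$, and in $C_1$ only the wave numbers $(1,1,-1)$, listed backward in time, contribute. Regarding amplitudes as functions of $r$, we find $C_1=\Lambda\,\cC$, where
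\begin{equation}\label{cubic}
\begin{gathered}
\cC[A_1,A_2,A_3](r)=\iint_{r<r_1<r_2}(r_1-r)^2A_1(r_1)A_2(r_2)\overline{A_3(r_3)}\dd r_1\dd r_2,\\
r_3=r_1+r_2-r,\qquad\Lambda=-\frac{2\pi i}{\lambda^2}\sum_j\frac{\mu_j'(0)}{m_j^3}.
\end{gathered}
\end{equation}
Write $\cC[A]=\cC[A,A,A]$. Then $\cC[r^{-2+i\sigma}]=J(\sigma)r^{-2+i\sigma}$, where
\begin{equation}\label{J}
J(\sigma)=\iint_{1<r_1<r_2}\frac{(r_1-1)^2}{(r_1r_2r_3)^2}\Big(\frac{r_1r_2}{r_3}\Big)^{i\sigma}\dd r_1\dd r_2,\qquad r_3=r_1+r_2-1 .
\end{equation}

\subsection{Comparison with the model}
From now on $r\ge r_0\ge1$. For a fixed $\beta\in(0,\frac14)$ we set
\begin{equation}\label{w}
w(r)=(r/T)^\beta+(r_0/r)^\beta,\qquad \varrho=r_0^{-1/2}+(\nu T^3)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:cons}
Let $E^\circ$ be regular, vanish for $r\ge T/2$, and satisfy $\norm{\partial_tE^\circ}_{H^1}\lesssim r^{-3}$. In (C):
\begin{itemize}
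\item[(a)] $\nn{\cN[E^\circ,0]-\cN^0[E^\circ]}_w\lesssim\varrho$.
\item[(b)] For fields with only the modes $\pm1$ and norm $\nn\cdot\lesssim1$, we have $\nn{Q_2}_w\lesssim\varrho$. Moreover $\nn{C_1-\Lambda\cC}_w\lesssim\varrho$ if two of the three amplitudes equal $A^\circ=E^\circ_1$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $E=E^\circ$, and let $g^0=U^0+W^0$ be the response in (M). Put $M=\mu'/\mu'(0)$ and $\tilde M=M-1$, so that $\tilde M/v\in H^1(\R)$. We have
\[
P_E(g-Mg^0)=-\kappa EM'g^0+\nu\cL(Mg^0).
\]
By \eqref{reg}, the first term is $O(r^{-7/2})$ in $L^2$, and $\cL(Mg^0)=\partial_v\Phi$ with $\norm\Phi_2\lesssim r^{-1/2}$. Using the dissipation in \eqref{energy},
\[
\norm{g-Mg^0}_2\lesssim r^{-5/2}+\big(\nu\log(T/r)\big)^{1/2}\lesssim\varrho\,w(r)r^{-3/2}.
\]
Next let $\partial_x\phi=E$, with $\phi$ of mean zero. For the operator with $\nu=0$,
\[
P_E\big(\tilde Mg^0+\kappa\mu'(0)\phi\,\tilde M/v\big)=\kappa EM'g^0+\kappa\mu'(0)\big(\partial_t\phi\,\tilde M/v+\kappa E\phi\,(\tilde M/v)'\big).
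\]
The right side is $O(r^{-3})$ in $L^2$, so $\norm{\tilde Mg^0}_2\lesssim r^{-2}\le\varrho\,w(r)r^{-3/2}$. The same arguments with $P_0$ give the same bounds for $U-MU^0$ and $\tilde MU^0$, and hence for $W-MW^0$ and $\tilde MW^0$. Now apply Lemma \ref{lem:U}(b) to
\begin{align*}
P_0(W-MW^0)&=-\kappa\partial_v\big(E(g-Mg^0)\big)-\kappa EM'g^0+\nu\cL(MW^0)&&\text{in (C)},\\
P_0(\tilde MW^0)&=-\kappa\partial_v(E\tilde Mg^0)+\kappa EM'g^0&&\text{in (M)},
\end{align*}
and add the results.

(b) Consider $Q_2$, and the terms of $C_1$ with wave numbers $(1,-1,1)$ or $(-1,1,1)$. There the frequency $\xi$ stays positive, and the decay of $\widehat{\mu'}$ bounds the kernels by $Ce^{-(t-t_2)}$ and $Ce^{-(t-t_1)-(t_2-t_3)}$ respectively. By Cauchy--Schwarz and \eqref{dyadic}, these terms are $O(r^{-3})$ in $L^2(I_r)$, which suffices.

For each species, the remaining term of $C_1$ is $q\kappa^3/(i\lambda^2)$ times
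\[
\iiint_{r<r_1<r_2<r_3<T}S\,\xi_1\xi_2\,\widehat{\mu'}(\xi_3)A_1(r_1)A_2(r_2)\overline{A_3(r_3)}\dd r_1\dd r_2\dd r_3 .
\]
Here $\xi_1$ and $\xi_2$ equal $(r_1-r)(1+O(\nu r_3))$, $\xi_3=r_1+r_2-r_3-r+O(\nu r_3^2)$, and $S=1+O(\nu r_3^3)$. Setting $\nu=0$ changes the kernel by $O(\nu T^2r_3(r_1-r)^2e^{-|\xi_3|})$. This changes the integral by $O(\nu T^2r^{-1})$, which is $O(\varrho\,w(r)r^{-2})$.

It remains to replace $\widehat{\mu'}$ by $2\pi\mu'(0)$ times the Dirac mass. If the arbitrary amplitude is $A_1$ or $A_2$, integrate first in $r_3$. If it is $A_3$, integrate first in $r_2$. There are two errors. One comes from $|\partial_rA^\circ|\lesssim r^{-3}$. The other comes from the endpoints of that integration, and is exponentially localized near $r_1=r$ or $2r_1=r_3+r$. After the second integration against $A^\circ$, both are at most $C\int_r^\infty z^{-2}|A_i(z)|\dd z\lesssim r^{-3}$, where $A_i$ is the arbitrary amplitude.
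\end{proof}

\section{Estimates on the explosive stage}\label{sec:expl}
\subsection{The self-similar profile}
Take $V_*$ and $\sigma$ from Lemma \ref{lem:Z}.

\begin{lemma}\label{lem:profile}
For small $\gamma>0$ there are $V=V_*+O(\gamma)$, $\alpha\approx\gamma^{1/2}$ and a real $e\in H^2(\T)$ with mean zero and $e_1=\alpha$, such that $E^*=r^{-2}e(x+\sigma\log(r/T))$ is regular, has type $3$ in $\nn\cdot$, and solves
\begin{equation}\label{profile}
D_kE_k^*=\cN^0_k[E^*]\qquad(k\ne0).
\end{equation}
Moreover $D_1=\Lambda J(\sigma)\alpha^2+O(\alpha^3)$, so that $|D_1|\approx\alpha^2$. None of $V,\alpha,e$ depends on $T$.
\end{lemma}
\begin{proof}
The model is invariant under translations in $x$ and under $(t,v,g,E)\mapsto(bt,v/b,g/b,E/b^2)$. Hence $\cN^0[E^*]=r^{-2}n(x+\sigma\log(r/T))$ for a function $n$ determined by $e$ and $V$.

Write $V=V_*+\gamma z_1$ and $\alpha^2=\gamma z_2$, and let $z^*$ be the solution of \eqref{balance}. Consider the set of $(z,e^\sharp)$ with
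\[
|z-z^*|\le z_2^*/2,\qquad\norm{e^\sharp}_{H^2}\le M_1\gamma,\qquad|e_2|\le M_2\gamma^{3/2}.
\]
It is convex, and compact in $\R^2\times H^1$. On this set, for small $\gamma$, \eqref{reg} and Lemma \ref{lem:exp} with $E'=0$ give
\[
\norm n_{H^2}\le C\gamma,\qquad|n_2|\le C(M_1)\gamma^{3/2},\qquad|n_1-\Lambda J\alpha^3|\le C(M_1,M_2)\gamma^2 .
\]
By \eqref{lip}, $n\in H^1$ depends continuously on $(z,e^\sharp)$. For $|k|\ge2$, \eqref{profile} reads $e_k=n_k/D_k$, and $|D_k|\gtrsim1$. Since $D_1=\gamma+d\gamma z_1+O(\gamma^2)$, for $k=1$ it reads
\[
1+dz_1-\Lambda_*J(\sigma)z_2=\text{a continuous function of $(z,e^\sharp)$ of size }O(\gamma^{1/2}).
\]
The left side is an invertible affine map $\R^2\to\mathbb C$ that vanishes at $z^*$. Choose $M_1$ large, then $M_2$ large, then $\gamma$ small. Schauder's theorem gives a solution.
\end{proof}

\subsection{The linearized amplitude equation}
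Put $s=\log(T/r)$, $s_*=\log(T/r_0)$ and $A^*=E_1^*$. Define $\cT$ by
\[
\cC[A^*a]=J(\sigma)\alpha^2A^*\,\cT[a],
\]
so that $\cT[1]=1$. As an operator on functions of $s$, $\cT$ depends only on $\sigma$. Fix a smooth function $0\le\chi\le1$ with $\chi(s)=0$ for $s\le1$ and $\chi(s)=1$ for $s\ge2$. For functions on $(0,s_*)$ set
\[
[y]=\nn{r^{-2}y}_w\approx\sup_s\frac{\norm y_{L^2(s-1,s)}}{e^{-\beta s}+e^{\beta(s-s_*)}} .
\]

Suppose that $|A|+r|A'|\lesssim r^{-2}$. The real-linear derivative of $\cC$ at $A$ maps $Y$ to $\int_r^\infty((k_1+k_2)Y+k_3\bar Y)(z)\dd z$, where
\begin{gather*}
k_1=(z-r)^2\int_z^\infty A(b)\bar A(z+b-r)\dd b,\qquad k_2=\int_r^z(b-r)^2A(b)\bar A(z+b-r)\dd b,\\
k_3=\int_r^{(z+r)/2}(b-r)^2A(b)A(z+r-b)\dd b .
\end{gather*}
These kernels vanish at $z=r$ and satisfy
\begin{equation}\label{kern}
|k_i|+r|\partial_rk_i|\lesssim1/z .
\end{equation}
Thus $\cT'[1]$ and $\cT'[\chi]$ are Volterra operators with kernels $O(e^{-2(s-s')})$. Replacing $1$ by $\chi$ affects only the region $r_2\ge r_3/2\gtrsim T$ in \eqref{cubic}, and changes $k_i$ by $O(z/T^2)$ for $z\le T$. Hence, for $0<s'<s$,
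\begin{equation}\label{forget}
|\cT[\chi](s)-1|+\big|\text{kernel of }(\cT'[\chi]-\cT'[1])\text{ at }(s,s')\big|\lesssim e^{-2s}.
\end{equation}

We do not need the profile to be stable. The next lemma shows that finitely many parameters suffice to remove its growing and neutral modes.

\begin{lemma}\label{lem:inv}
There are $\beta\in(0,\frac14)$, $C_*$ and a finite-dimensional real space $\Psi\subset C_c^\infty(0,\infty)$, depending only on $\sigma$, with the following property. For every $s_*>1$ there is a real-linear map $f\mapsto(y,\psi)$, with $\psi\in\Psi$, such that
\[
y-\cT'[\chi]y=f+\psi\ \text{ on }(0,s_*),\qquad[y]+|\psi|\le C_*[f].
\]
\end{lemma}
\begin{proof}
The operator $\cT'[1]$ is convolution with a real $2\times2$ matrix kernel $\mathsf k(s)=O(e^{-2s})\mathbf 1_{s>0}$. The function $\det(I-\int e^{-zs}\mathsf k(s)\dd s)$ is analytic for $\re z>-2$, and tends to $1$ as $|\im z|\to\infty$, uniformly for $|\re z|\le1$. So it has finitely many zeros in this strip, and we choose $\beta$ so that none lies on $\re z=\pm\beta$. By Wiener's lemma \cite{GLS}, $I-\cT'[1]$ is invertible on the spaces $X_\pm$ of functions on $\R$ with norms $\sup_se^{\pm\beta s}\norm f_{L^2(s-1,s)}$.

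Let $y_+\in X_+$ and $y_-\in X_-$ be the preimages of $f\mathbf 1_{(0,s_*/2)}$ and $f\mathbf 1_{(s_*/2,s_*)}$. Their norms are $O([f])$ and $O(e^{-\beta s_*}[f])$. Thus $y=(y_++y_-)\mathbf 1_{s>0}$ satisfies $[y]\lesssim[f]$ and
\[
y-\cT'[\chi]y=f+\cZ(y_++y_-),\qquad \cZ=\cT'[1]-\cT'[\chi]\mathbf 1_{s>0}.
\]
By \eqref{kern} and \eqref{forget}, $\cZ$ has kernel $O(e^{-s-|s'|})$ for $s>0$. It is therefore Hilbert--Schmidt from $L^2(\R,e^{-|s|}\dd s)$ to $L^2(\R_+,e^s\dd s)$. The norm of $y_++y_-$ in the first space is $O([f])$, and the norm of the second space controls $[\,\cdot\,]$. Approximate $\cZ$ in operator norm by a finite-rank operator $\cZ_0$ with range $\Psi\subset C_c^\infty(0,\infty)$, and put $\psi=\cZ_0(y_++y_-)$. This solves the equation up to an error of norm at most $\frac12[f]$. A Neumann series removes the error.
\end{proof}

\subsection{Proof of Proposition \ref{prop:expl}}
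The parameters are chosen in this order: $\eta_0$ small, $s_0$ large, $\gamma$ (and hence $\alpha$) small, $r_0$ large, $\nu$ small. The first two do not depend on $\lambda$. The last two ensure that $\varrho\le\alpha^4$, and that all $o(1)$ terms are at most $\alpha^4$. Constants may depend on $s_0$ unless we say otherwise.

Let $\psi_0=(\chi-\cT[\chi])(1-\chi(s-s_0))\in C_c^\infty(0,\infty)$. By \eqref{forget},
\begin{equation}\label{psi0}
[\,\cT[\chi]-\chi+\psi_0\,]\le Ce^{-s_0},
\end{equation}
with $C$ independent of $s_0$. Let $\cU$ consist of the functions $\varphi$ given by
\[
\varphi(1-e^{-s})=i\lambda^2D_1\alpha\,e^{(2-i\sigma)s}(\psi_0+\psi)(s),\qquad\psi\in\Psi,\quad|\psi|\le1 .
\]
Shift time so that $t_{\rm e}$ becomes $-T$, and let $h=g(-T)$. By \eqref{landing},
\begin{equation}\label{H1}
\norm h_*\lesssim\alpha^3,\qquad\nn{H_1-D_1A^*(\psi_0+\psi)}_w=o(1).
\end{equation}
Put $E^\circ=\chi E^*$, and write the first mode of the true field as $A=A^*(\chi+y)$. In Steps 1 and 2 we work on an interval $0<s<s_1$ on which $[y]\le1$.

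\medskip\noindent\textbf{Step 1: the higher modes.}
By \eqref{closed} and \eqref{profile},
\begin{align*}
(1+K_k*)(E-E^\circ)_k={}&\big(\cN_k[E,h]-\cN_k[E^\circ,0]\big)+\big(\cN_k^0[E^\circ]-\cN_k^0[E^*]\big)+D_k(E^*-E^\circ)_k\\
&+\big(\cN_k[E^\circ,0]-\cN_k^0[E^\circ]\big)+(D_k-1-K_k*)E_k^\circ .
\end{align*}
The second line is $O(\varrho)$ in $\nn\cdot_w$, by Lemmas \ref{lem:cons}(a) and \ref{lem:lin}(a) and the bound $\norm{\partial_tE^\circ}_{H^1}\lesssim r^{-3}$. The field $E^*-E^\circ$ has type $3$ in $\nn\cdot_w$, because $w\gtrsim1$ on its support. Also $w\le2$ for $r_0\le r\le T$, so a type of $E-E^\circ$ in $\nn\cdot_w$ gives the same type of $E$ in $\nn\cdot$.

As long as $\nn{(E-E^\circ)^\sharp}_w\le\alpha$, the difference $E-E^\circ$ has type $1$. Lemma \ref{lem:exp}, used in both (C) and (M), then bounds the modes $|k|\ge2$ of the right side by $C\alpha^2$. By \eqref{dyadic}, a causal operator bounded on $L^2_t$ is bounded for $\nn\cdot_w$. So Lemma \ref{lem:lin}(c) gives $\nn{(E-E^\circ)^\sharp}_w\lesssim\alpha^2$, and by continuity this holds on all of $(0,s_1)$. Thus $E-E^\circ$ has type $2$. The same identity for $k=2$, with Lemmas \ref{lem:exp} and \ref{lem:cons}(b), shows that it has type $3$.

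\medskip\noindent\textbf{Step 2: the first mode.}
Passing through $E^\circ$ in the same way, Lemmas \ref{lem:exp} and \ref{lem:cons} give, in $\nn\cdot_w$,
\[
\cR_1[E,h]=\cN^0_1[E^*]-\Lambda\cC[A^*]+O(\alpha^4)=(D_1-\Lambda J\alpha^2)A^*+O(\alpha^4).
\]
Set $a=\cT[\chi]+\cT'[\chi]y$. Expand $C_1$ around $A^\circ$, and use Lemma \ref{lem:cons}(b) for the terms of order zero and one in $y$. This gives
\[
C_1(E^\flat,E^\flat,E^\flat)=\Lambda J\alpha^2A^*a+O(\alpha^3[y]^2+\varrho),
\]
with a constant independent of $s_0$. We have $D_1-\Lambda J\alpha^2=O(\alpha^3)$, and $[1-a]\lesssim1$ by \eqref{forget}. So \eqref{closed} and \eqref{H1} yield
\[
(1+K_1*)A=D_1\tilde A+O(\alpha^3[y]^2)+O(\alpha^4),\qquad \tilde A=A^*(a+\psi_0+\psi).
\]
The function $\tilde A$ vanishes near $t=-T$, and $|\partial_t\tilde A|\lesssim r^{-3}$ by \eqref{kern}. Hence $D_1\tilde A=(1+K_1*)\tilde A+O(\varrho)$. Now invert $1+K_1*$, at the cost $O(\alpha^{-2})$, and divide by $A^*$. Together with \eqref{psi0}, we obtain
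\begin{equation}\label{f}
f:=y-\cT'[\chi]y-\psi\qquad\text{satisfies}\qquad[f]\le C[y]^2+Ce^{-s_0}+C(s_0)\alpha,
\end{equation}
where $C$ is independent of $s_0$. We fix $\eta_0$, $s_0$ and $\gamma$ so that $[y]\le2\eta_0$ implies $[f]\le c\eta_0/C_*$, for a small absolute constant $c$.

\medskip\noindent\textbf{Step 3: the choice of $\psi$.}
For each $\psi$ the solution is global, so $y$ and $f$ are defined on $(0,s_*)$. Let $\mathsf n(s)$ be the norm $[y]$ computed on $(0,s)$. It is nondecreasing in $s$, continuous in $(s,\psi)$, and zero at $s=0$. Put
\[
\tilde f(s)=f(s)\big(1-\chi(\mathsf n(s)/\eta_0)\big).
\]
By \eqref{f}, $[\tilde f]\le\eta_0/2C_*$. Let $(\tilde y,\tilde\psi)$ be the pair that Lemma \ref{lem:inv} assigns to $\tilde f$. The map $\psi\mapsto\tilde\psi$ is continuous and sends the closed unit ball of $\Psi$ into itself. By Brouwer's theorem it has a fixed point.

For this $\psi$, and as long as $\mathsf n\le\eta_0$, the functions $y$ and $\tilde y$ solve the same linear Volterra equation. They therefore coincide, and so $\mathsf n\le\eta_0/2$. By continuity, $[y]\le\eta_0/2$ on $(0,s_*)$. Since $w\le2$, $\eta_0$ is small, and $\chi=1$ for $r\le T/10$, the proposition follows.\qed

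\section{Estimates on the echo stage}\label{sec:echo}
In this section we prove Proposition \ref{prop:echo}. Constants may now depend on $\lambda$.

\subsection{The data}
Let $L=\lceil\nu^{-\delta'}\rceil$, where $\delta'=\min(\delta,1)/(10N+40)$. Define
\[
\nu T^3=L^{-1/16},\qquad\Gamma=L^{1/2},\qquad B=L^{3/8},\qquad t_{\rm e}=BT/L,\qquad\eps=\eps_0\Gamma L^2/T,
\]
where $\eps_0$ is a small constant. The background wave will have amplitude $\eps$ and wave number $L$, and each echo will gain a factor of order $\Gamma$. Note that $\nu L^2t_{\rm e}^3=L^{1/16}$. So by the time $t_{\rm e}$ collisions have erased the wave, but have not affected the mode $k=1$.

On $[0,t_{\rm e}]$ we use the variables
\[
\tau=1+t_\nu,\qquad\bar\tau=L\tau/T\le2B,\qquad f(t,k,\eta)=\widehat g(t,k,\xi),\qquad\xi=e^{\nu t}(\eta-k\tau).
\]
Multiplication by $E$ becomes $\sum_lE_l\,f(k-l,\eta-l\tau)$, which leaves $\xi$ unchanged. Let $k_n=1+nL$, and define $b_0,\dots,b_{n_0}$ by
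\begin{equation}\label{rec}
b_0(\eta)=T^{-2}\varphi(\eta/T),\qquad b_{n-1}(\eta)=-\frac{2\pi\kappa_1\mu_1(0)\,\eps L\eta}{\lambda^2k_n^3}\,b_n(\eta).
\end{equation}
Then $b_n=T^{-2}\Gamma^{-n}\varphi_n(\eta/T)$, with $\varphi_n$ bounded in $C_c^\infty(0,1)$. We take $g_{2,in}=0$ and
\[
g_{1,in}=2\mu_1(v)\re\Big(\eps\,e^{iL(x-v)}+\mu_1(0)^{-1}e^{ik_{n_0}(x-v)}\,\check b_{n_0}(v)\Big),
\]
where $\check b$ is the inverse Fourier transform. The two terms are the \emph{background} and the \emph{seed}. We have $\norm{g_{1,in}/\mu_1}_{C^N}\lesssim\eps L^N+\Gamma^{-n_0}T^N$. This is at most $\nu^{1/3-\delta}$ if $n_0$ is large, depending only on $N$ and $\delta$.

Decompose $g=g^{\rm b}+g^{\rm lin}+g^{\rm nl}$, where the initial values are the background, the seed and $0$, and
\[
P_0g^{\rm b}=0,\qquad P_0g^{\rm lin}=-\kappa E\partial_v(\mu+g^{\rm b}),\qquad P_0g^{\rm nl}=-\kappa E\partial_v(g^{\rm lin}+g^{\rm nl}).
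\]
For the first species $f^{\rm b}(t,\pm L,\eta)=\eps S\widehat\mu_1(\eta)$. Equation \eqref{volt} takes the form
\begin{equation}\label{echoeq}
(1+K*)E=E^{\rm free}+\cK E+E^{\rm nl}.
\end{equation}
The three terms come from the data, from $Eg^{\rm b}$, and from $E(g^{\rm lin}+g^{\rm nl})$.

\subsection{The norms}
Put $|k|_*=|k|/L+\dist(k,L\Z)$ and $\Theta(k,\eta)=|k|_*+|\eta|/T$. Define
\[
\omega=\Gamma^{\max(k\sgn(\xi)/L,\,-1)}(1+|k|_*)^2e^{\ell(t)\Theta(k,\eta)},\qquad
\omega_E=\Gamma^{|k|/L}(1+|k|_*)^2e^{\ell(t)\Theta(k,k\tau)} .
\]
A mode with $k\xi>0$ has yet to unmix, and its weight anticipates the $|k|/L$ echoes that it can cause. The background has $k\xi<0$, and its weight $\Gamma^{-1}$ offsets its size. The power of $\Gamma$ in $\omega$ is nonincreasing in $t$ at fixed $(k,\eta)$. With $\vartheta=1+\bar\tau^{-3}$, set
\[
\norm g_t=T^{3/2}\norm{\omega f(t)}_{\ell^2_kL^2_\eta},\qquad\mathsf e(t)=T\norm{\omega_EE_k}_{\ell^2_k},\qquad
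X[E]=LT^{3/2}\norm{\vartheta(|k|+L)^{1/2}\omega_EE_k}_{L^2_t\ell^2_k}.
\]
The radius $\ell$ is defined, for a large constant $C'$, by
\[
\ell(t)=2+(1+\bar\tau)^{-1/2}-C'B\int_0^t\mathsf e(t')\dd t',
\]
and we work on an interval on which $\ell\ge1$. The function $\Theta$ is subadditive, and $\sum_k(1+|k|_*)^{-4}\lesssim1$ uniformly in $L$. Hence
\begin{equation}\label{prod}
\norm{Eg}_t\lesssim T^{-1}\mathsf e(t)\norm g_t,\qquad\int\mathsf e\dd t\le B^{1/2}L^{-2}X[E],\qquad T^{3/2}\norm g_2\lesssim\Gamma\norm g_t .
\end{equation}
By Lemma \ref{lem:lin}(b), $(1+K*)^{-1}$ is bounded for $X$. To make all norms finite a priori, one performs the estimates below with the quadratic term of \eqref{VP} cut off to $|k|,|\xi|\le R$. They are uniform in large $R$, and pass to the limit by compactness and uniqueness.

\subsection{The echo operator}
\begin{lemma}\label{lem:K}
For every field, $X[\cK E]\le C\eps_0X[E]$, with $C$ independent of $\eps_0$ and $n_0$.
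\end{lemma}
\begin{proof}
By symmetry take $k\ge1$. With $l=k\pm L$ and $\zeta=k\tau-l\tau'$, the kernel that maps $E_l(t')$ to $(\cK E)_k(t)$ is $O(\eps(\tau-\tau')|\widehat\mu_1(\zeta)|)$. By Schur's test, the kernel $e^{-|\zeta|}$ has norm $O(|kl|^{-1/2})$ on $L^2$.

Where $|\zeta|\ge L\tau'/2\ge L/2$, the Gaussian $\widehat\mu_1$ absorbs the ratio of the weights and leaves a factor $e^{-L}$. This covers $l=k-L$, for which $\zeta\ge L\tau'$. It remains to treat $l=k+L$ and $|\zeta|\le L\tau'/2$. Write $\bar k=k/L$ and $\bar l=l/L$. Then $\tau-\tau'\approx\tau'/\bar k$, and so
\[
\ell(t')-\ell(t)\gtrsim\bar l^{-1}\bar\tau'(1+\bar\tau')^{-3/2}.
\]
Also $\Theta(k,k\tau)\le\Theta(l,l\tau')+|\zeta|/T$, and the power of $\Gamma$ drops by one. The weighted operator norm is therefore at most $C\eps_0\sup\Omega$, where
\[
\Omega=\bar\tau'\,\bar k^{-3/2}\,\frac{\vartheta(t)}{\vartheta(t')}\exp\Big(-\frac{c\,\bar\tau'}{(1+\bar\tau')^{3/2}}\Big(\bar\tau'+\frac{\dist(k,L\Z)}{\bar l}\Big)\Big).
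\]
If $\bar k\ge\frac12$, then $\Omega\lesssim1$. If $\bar k<\frac12$, we have $\bar k\gtrsim\bar\tau'/\bar\tau$, and so $\dist(k,L\Z)=k\gtrsim L^{5/8}\bar\tau'$. For $\bar\tau'\ge L^{-1/4}$ the exponential is then at most $e^{-cL^{1/8}}$. For $\bar\tau'\le L^{-1/4}$,
\[
\Omega\lesssim\bar\tau'(\bar\tau/\bar\tau')^{3/2}\big(\bar\tau'^3+(\bar\tau'/\bar\tau)^3\big)\lesssim L^{-5/8}B^{3/2}+1\lesssim1.\qedhere
\]
\end{proof}

Fix $\eps_0$ so that $(1+K*)^{-1}\cK$ has norm at most $\frac12$. The echo chain is the real field $E^{\rm ch}$ with modes
\[
E^{\rm ch}_{k_n}(t)=\frac{b_n(k_n\tau)}{i\lambda^2k_n},\qquad1\le n\le n_0,
\]
and their conjugates. It is supported where $\bar\tau\approx1$, and $X[E^{\rm ch}]\le X_0$ for a constant $X_0\ge1$. We claim that
\begin{equation}\label{resid}
X\big[E^{\rm free}+\cK E^{\rm ch}-(1+K*)E^{\rm ch}\big]=o(1).
\end{equation}
Indeed, for $\eta\approx T$, the mode $k_n$ acting on the mode $-L$ of the background produces
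\begin{equation}\label{onestep}
-i\kappa_1\eps\int S\,e^{\nu t'}(\eta-k_{n-1}\tau')\,E^{\rm ch}_{k_n}(t')\,\widehat\mu_1(\eta-k_n\tau')\dd t'=b_{n-1}(\eta)+o(T^{-2}\Gamma^{1-n}).
\end{equation}
Here we used $S=1+O(\nu T^3)$, $\int\widehat\mu_1=2\pi\mu_1(0)$, the fact that $b_n$ varies on the scale $T$, and \eqref{rec}. Taking $\eta=k_{n-1}\tau$ shows that $\cK E^{\rm ch}$ reproduces the modes $k_1,\dots,k_{n_0-1}$ of $E^{\rm ch}$ with relative error $o(1)$. In the same way the free field of the seed reproduces the mode $k_{n_0}$.

All other contributions to $E^{\rm free}+\cK E^{\rm ch}$ carry a Gaussian factor $e^{-cL^2}$ or smaller. These are the field of the background, the couplings $k_n\to k_{n+1}$, the tails outside $\bar\tau\approx1$, and the mode $k_0=1$, for which $k_0\tau\ll T$. Finally $X[K*E^{\rm ch}]\lesssim L^{-2}$ by Lemma \ref{lem:lin}(a). This proves \eqref{resid}.

\subsection{Nonlinear contributions}
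Assume that $X[E]\le2X_0$ on a subinterval $[0,t]$. By \eqref{prod}, $B\int\mathsf e\lesssim B^{3/2}L^{-2}$, so $\ell\ge\frac32$ there.

For the background we have $\omega|f^{\rm b}(t,\pm L,\zeta)|\jap\zeta^2\lesssim\eps\Gamma^{-1}e^{-|\zeta|}$ and $|\xi|\lesssim Lt_{\rm e}\jap\zeta$. Note that $\eps\Gamma^{-1}Lt_{\rm e}\le BL^2$. Duhamel's formula and Schur's test then give
\[
\norm{g^{\rm lin}}_t\lesssim1+(1+BL^2)\,T^{3/2}\norm{|l|^{-1/2}\omega_EE_l}_{L^2_t\ell^2_l}\lesssim BL^{1/2}.
\]
The three terms are the seed, the source $E\mu'$ and the source $E\partial_vg^{\rm b}$. On the part created by $E_l$ we have $|\xi|\lesssim BT\jap{l/L}\jap\zeta$. Since $|l|^{-1/2}\jap{l/L}\lesssim\jap{l/L}^{1/2}$, also
\[
\norm{T^{-1}\partial_vg^{\rm lin}}_t\lesssim B^2L^{1/2}.
\]
Multiplication by $E$ commutes with $|\xi|^{1/2}$, and $|\xi|\lesssim BT\Theta$. So \eqref{prod} gives
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\norm{g^{\rm nl}}_t^2\le(\dot\ell+CB\mathsf e)\norm{\Theta^{1/2}g^{\rm nl}}_t^2+C\mathsf e\,\norm{T^{-1}\partial_vg^{\rm lin}}_t\norm{g^{\rm nl}}_t .
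\]
For $C'\ge C$ the first term is nonpositive, and therefore
\begin{equation}\label{gnl}
\norm{g^{\rm nl}}_t\lesssim B^{5/2}L^{-3/2}=L^{-9/16}.
\end{equation}

In the integral \eqref{volt} defining $E_k^{\rm nl}(t)$, the integrand is evaluated at $\eta=k\tau$. There $\xi$ has the sign of $k$ and $|\xi|\le|k|t_{\rm e}$, so $\omega_E(t,k)\le\omega(t',k,k\tau)$. Minkowski's inequality and the change of variables $t\mapsto\eta$ give
\[
X[E^{\rm nl}]\lesssim L^{3/2}\,\frac{t_{\rm e}}T\int\vartheta\,\mathsf e\,\norm{g^{\rm lin}+g^{\rm nl}}_{t'}\dd t'\lesssim L^{3/2}\cdot\frac BL\cdot\frac{B^{1/2}}{L^2}\cdot BL^{1/2}=L^{-1/16}.
\]
Combining this with \eqref{echoeq}, Lemma \ref{lem:K} and \eqref{resid}, we obtain
\begin{equation}\label{close}
X[E-E^{\rm ch}]=o(1).
\end{equation}
This improves the assumption on $X[E]$, so all these bounds hold up to $t_{\rm e}$.

\subsection{The state at time $t_{\rm e}$}
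We estimate each part of $g(t_{\rm e})$ in the norm $T^{3/2}\norm\cdot_2$.

By \eqref{prod} and \eqref{gnl}, $g^{\rm nl}$ is $O(L^{-1/16})$. The free evolution of the seed is $O(\Gamma^{-n_0})$. The part of $g^{\rm lin}$ with source $E\mu'$ is $O(\Gamma L^{-3/2})$.

Next consider $g^{\rm b}$, and the modes $|k|\ge L/2$ of the part with source $E\partial_vg^{\rm b}$. These have had wave number at least $L/2$ throughout $[0,t_{\rm e}]$, with at most one change. By \eqref{S} they carry the factor $e^{-c\nu L^2t_{\rm e}^3}=e^{-cL^{1/16}}$, and are $o(1)$.

The modes $|k|<L/2$ of that part come from $E_l$ with $\big||l|-L\big|<L/2$. For these $l$ we have $\omega_E\gtrsim\Gamma\bar\tau$. By Schur's test and \eqref{close}, $E-E^{\rm ch}$ contributes at most
\[
CT^{3/2}\,\eps T\,L^{-1/2}\norm{\bar\tau(E-E^{\rm ch})_l}_{L^2_t\ell^2_l}\lesssim X[E-E^{\rm ch}]=o(1).
\]
By \eqref{onestep} with $n=1$, the field $E^{\rm ch}$ contributes $b_0(\eta)$ in the mode $1$, and its conjugate, up to $o(1)$. In this mode $\xi=\eta+o(T)$ at time $t_{\rm e}$, so the contribution is $h_\varphi+o(1)$. All estimates are uniform for $\varphi\in\cU$. This proves Proposition \ref{prop:echo}.\qed

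\section{Landau damping below the threshold}\label{sec:stab}
We prove Theorem \ref{thm}(A) by a bootstrap in the manner of \cite{FR,B17}. Now $\tau=t_\nu$, and again $f(t,k,\eta)=\widehat g(t,k,e^{\nu t}(\eta-k\tau))$. Assume that, on some time interval starting at $0$,
\begin{equation}\label{boot}
\cX:=\Big\|\sup_t\,e^{\nu^{1/3}t}(|k|\jap\tau)^N|E_k(t)|\Big\|_{\ell^2_k}\le2C_0\eps .
\end{equation}
Factors $e^{C\nu t}$, and $\jap t/\jap\tau\lesssim e^{\nu t}$, will be absorbed by a fraction of $e^{-\nu^{1/3}t}$.

\subsection{Estimates on the distribution function}
The vector field $Y=\tau\partial_x+e^{-\nu t}\partial_v$ has symbol $i\eta$ and commutes with $P_0$. Let
\[
\cE_n=\sum_{a+b\le n}\norm{\jap v\partial_x^aY^bg}_2,\qquad\text{so that}\qquad\big\|\sup_\eta\jap{k,\eta}^n|f|\big\|_{\ell^2_k}\lesssim\cE_n .
\]
Apply $\partial_x^aY^b$ to the equation, and use $\partial_v=e^{\nu t}(Y-\tau\partial_x)$ in the commutators. Terms with at most $N-3$ derivatives on $E$ have an integrable coefficient. The others involve only $\cE_3$. The weighted version of \eqref{energy} thus gives, for $n\le N$,
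\[
\dot\cE_n\le C\nu\cE_n+C\eps\,e^{-\frac34\nu^{1/3}t}\Big(\jap t^{n-N}+\jap t^{-2}\cE_n+\mathbf 1_{n\ge N-2}\jap t\,\cE_3\Big).
\]
Since $N\ge7$ and $\eps\le\nu^{1/3}$, we obtain $\cE_4\lesssim\eps e^{C\nu t}$ and $\cE_N\lesssim\eps\jap te^{C\nu t}$.

It follows that the Fourier transform of $E\partial_v(\mu+g)$ is $O(\eps\jap t^{-3}e^{-\nu^{1/3}t/2}\jap{k,\eta}^{-3})$. Duhamel's formula and \eqref{S} give
\begin{equation}\label{point}
\begin{gathered}
|f(t,k,\eta)|\lesssim\eps\jap{k,\eta}^{-3}\big(\mathbf 1_{k=0}+e^{-\nu^{1/3}t/2}\big),\\
|\widehat g(t,0,\xi)|\lesssim\eps\jap\xi^{-3}\quad\text{for }t\ge1/\nu .
\end{gathered}
\end{equation}
For the second bound, the contributions from times before $t/2$ carry $e^{-c\xi^2}$. For the later ones, $e^{-\nu^{1/3}t/4}$ absorbs the change from $\eta$ to $\xi$.

\subsection{Estimate on the field}
By Lemma \ref{lem:lin}(b), it suffices to bound the right side of \eqref{volt} in the norm \eqref{boot}. The data contribute at most $C_0\eps$ to $\cX$, which fixes $C_0$. By \eqref{S}, the nonlinear term is at most
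\[
C\nu^{-1/3}|k|^{-2/3}\sum_l\int_0^te^{-2\nu^{1/3}(t-t')}|E_l(t')|\,|f(t',k-l,\zeta)|\dd t',\qquad\zeta=k\tau-l\tau' .
\]

For $t'\le1/\nu$ we use $|k|\jap\tau\le|l|\jap{\tau'}+\jap{k-l,\zeta}$. When the weight falls on $E$, \eqref{point} gives $\int|f|\dd t'\lesssim\eps\jap{k-l}^{-2}$. When it falls on $f$, we use $\int_0^{1/\nu}\jap{t'}^{-N}\cE_N\dd t'\lesssim\eps$.

For $t'\ge1/\nu$ we have $\tau\approx\tau'$. If $l=k$, then \eqref{point} gives $\int e^{-\nu(t-t')}|\widehat g(t',0,k(t-t')_\nu)|\dd t'\lesssim\eps$. If $l\ne k$, the factor $|k|^{-2/3}$ leaves fewer than $N-\frac12$ derivatives in $x$ to distribute. Interpolating between $\cE_N$ and \eqref{point},
\[
\big\||k|^{N-1/2}\sup_\eta|f(t',k,\eta)|\big\|_{\ell^2(k\ne0)}\lesssim\eps\jap{t'}e^{-c\nu^{1/3}t'},
\]
and the integral of this over $t'\ge1/\nu$ is $O(\eps)$.

By Young's inequality, $\cX\le C_0\eps+C\nu^{-1/3}\eps\,\cX$. For small $c_0$ this improves \eqref{boot}, which therefore holds for all time. The first two bounds of Theorem \ref{thm}(A) follow from \eqref{boot} and \eqref{point}. The third follows from $\frac{\mathrm d}{\mathrm dt}\norm g_{L^1}\lesssim\norm E_{L^1}$.\qed

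\appendix
\section{Properties of the dispersion function}
In Lemma \ref{lem:Z} the Maxwellians are those of the original frame.

\begin{lemma}\label{lem:Z}
Assume \eqref{H}.
\begin{itemize}
\item[(a)] There is $V_*\in\R$ with $Z(V_*)=-\lambda_*^2$ and $\mu_j'(V_*)\ne0$. The number $d=Z'(V_*)/\lambda_*^2$ is not real, and $\Lambda_*=-2\pi i\lambda_*^{-2}\sum_j\mu_j'(V_*)/m_j^3$ is not zero.
\item[(b)] For $\lambda>\lambda_*$ near $\lambda_*$ and $\im z\ge0$, we have $|\lambda^2+Z(z)|\gtrsim\gamma$, and $|\lambda^2k^2+Z(z)|\gtrsim k^2$ for $k\ge2$.
\item[(c)] There is $\sigma\in\R$ such that $d$ and $\Lambda_*J(\sigma)$ are independent over $\R$, and the real solution $z^*$ of
\begin{equation}\label{balance}
1+dz_1=\Lambda_*J(\sigma)z_2
\end{equation}
has $z_2^*>0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose that $G'$ changes sign only at one point $v_0$. If $\im z>0$ and $Z(z)$ is real, then $Z(z)=-\int(v-v_0)G'|v-z|^{-2}\dd v>0$. This contradicts \eqref{H}, so $G'$ changes sign at least three times. Its zeros lie strictly between $u_1$ and $u_2$. They are the zeros there of $\log(-m_2\mu_1'/m_1\mu_2')$, whose third derivative has a fixed sign. By Rolle's theorem there are exactly three, and all are simple.

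The function $Z$ is an open map and tends to $0$ at infinity in $\im z\ge0$. Hence the maximum defining $\lambda_*$ is attained at a real point $V_*$. On the real line $\im Z=-\pi G'$, so $G'(V_*)=0$ and $\im Z'(V_*)\ne0$. Finally,
\[
\sum_j\frac{\mu_j'(V_*)}{m_j^3}=\frac{\mu_1'(V_*)}{m_1}\Big(\frac1{m_1^2}-\frac1{m_2^2}\Big)\ne0 .
\]

(b) The compact set $Z(\{\im z\ge0\})\cup\{0\}$ misses $(-\infty,-\lambda_*^2)$, which gives the bound for $k\ge2$. By (a), the curve $Z(\R)$ passes through $-\lambda_*^2$ finitely often, and transversally to the real axis. This gives the first bound for real $z$, and the minimum modulus principle extends it.

(c) The set $\Pi=\{(1+dz_1)/z_2:z_1\in\R,\ z_2>0\}$ is an open half-plane bounded by $d\R$. We must show that $\Lambda_*J(\R)$ meets $\Pi$. In \eqref{J},
\[
\frac{r_1r_2}{r_3}=1+\frac{(r_1-1)(r_2-1)}{r_1+r_2-1}\ge1+\frac{(r_1-1)^2}{2r_1-1}.
\]
So $J$ extends to a bounded holomorphic function on the upper half-plane, continuous up to $\R$, with $0<J(iy)\lesssim y^{-3/2}$ as $y\to\infty$. Suppose that $\Lambda_*J(\R)$ misses $\Pi$. Then $\re(bJ)\ge0$ on $\R$ for some $b\ne0$, and hence on the upper half-plane. Since $J$ is not constant, $\re(bJ)$ is positive there. Harnack's inequality gives $\re(bJ(iy))\gtrsim1/y$, a contradiction.
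\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Part (a) follows from the formula for $K_k$, since $\int_0^ts_\nu\dd s\gtrsim\min(t^2,t/\nu)$ and $0\le t-t_\nu\le\nu t^2$. For $k\ge1$ the symbol of $1+K_k^0*$ is
\[
1+\int_0^\infty e^{ikzt}K_k^0(t)\dd t=1+\frac{Z(V+z)}{\lambda^2k^2}.
\]
It has no zeros for $\im z\ge-a$, if $a=a(\lambda)\in(0,1)$ is small. For $\nu=0$, part (b) follows from a Neumann series when $|k|$ is large, and from the Paley--Wiener theorem \cite{GLS} for the finitely many other $k$. Part (c) for $\nu=0$ follows from Plancherel's theorem and Lemma \ref{lem:Z}(b). Both persist for small $\nu$ by (a).
\end{proof}

\end{document}
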